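\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\DD}{\mathcal{D}}
\begin{document}
\title{Uniqueness and non-uniqueness of weak solutions for doubly nonlinear diffusion equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_t(|u|^{q-1}u)=\Div A(t,x,\nabla u)$ with zero Dirichlet data, where $A$ is strongly monotone and homogeneous of degree $p-1$ in the gradient and only measurable in $(t,x)$. In dimension $d\geq2$ we show that weak solutions are unique for all such $A$ if and only if $q$ lies in the closed interval between $1$ and $p-1$. If $A$ has a potential, uniqueness holds for $q>1-1/p$ and can fail for $q<1-1/p$. In particular, the porous medium equation $\partial_t\rho=\Div(a(t,x)\nabla(|\rho|^{m-1}\rho))$ with a bounded, symmetric, uniformly elliptic matrix $a$ has at most one weak solution if $0<m<2$, while for every $m>2$ it can have two nonnegative solutions with the same data. The proofs use a product rule for renormalizations of two solutions and an analysis of the energy near the level $u=0$.
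\end{abstract}

\section{Introduction}
\subsection{Motivation of the study}
Doubly nonlinear equations of the form $\partial_t(|u|^{q-1}u)=\Div A(t,x,\nabla u)$ describe filtration through a medium whose permeability is encoded in $A$. If $A$ grows like $|\nabla u|^{p-1}$, they include the porous medium and fast diffusion equations ($p=2$, $q=1/m$), the $p$-Laplace evolution ($q=1$) and Trudinger's equation ($q=p-1$). Their regularity theory needs no more than measurability of $A$ in $(t,x)$ (see, e.g., \cite{DGV,KK}). It is natural to ask whether the same is true of uniqueness.

For $q=1$ uniqueness follows from monotonicity. For $q\neq1$, Alt and Luckhaus \cite{AL} proved it when the time derivative is an integrable function, and for linear $A$ under a bound on the time derivative of the coefficients. Otto \cite{Otto} obtained an $L^1$-contraction principle for weak solutions by doubling the time variable, and this was extended to renormalized solutions in \cite{CW}. Doubling compares the equation at two different times, so it is suited to operators that are independent of $t$ or regular in $t$. More recent work treats the model operator with boundary values that depend on time (see \cite{LL,BS}, and \cite{ALP,AP} for sign-changing solutions of Trudinger's equation). To our knowledge, uniqueness for coefficients that are only measurable in time has not been decided for any $q\neq1$, not even for the porous medium equation.

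Our starting point is the method of Sapountzoglou and Zimmermann \cite{SZ} for the stochastic $p$-Laplace equation with $L^1$-data, which builds on \cite{BM}. They use a product rule for nonlinear functions of two solutions, cut off the level $|u|=\infty$, and control the errors by the energy on level strips. No doubling of variables is involved. We apply this method at the level $u=0$, where the time derivative degenerates. A difference is that the energy on thin strips does not tend to zero there, since mass flows through this level. We show that for certain exponents the resulting errors cancel, and that for the other exponents uniqueness is false.

Several further ideas have antecedents. Homogeneous test functions of two solutions go back to D\'iaz and Sa\'a \cite{DS}, and cutoffs at the level zero are central in the work of Fehrman and Gess \cite{FG}. The bookkeeping in Section~\ref{s:uni} is modelled on Tanaka's formula. Our counterexample exploits the fact, found by Akagi and Oka \cite{AO}, that space-time homogenization of nonlinear diffusion at the parabolic scale gives a diffusivity that depends on the solution. For elliptic equations, a rough dependence of the coefficients on the solution is known to destroy uniqueness \cite{AC}.

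\subsection{Statement of the problem}
Let $D\subset\R^d$ be bounded and open, $T>0$, $Q_t=(0,t)\times D$, $1<p<\infty$ and $q>0$. We write $p'=p/(p-1)$ and $b(r)=|r|^{q-1}r$. For $u_0\in L^\infty(D)$ we consider
\begin{equation}\label{P}
\begin{aligned}
\partial_t b(u)-\Div A(t,x,\nabla u)&=0&&\text{in }Q_T,\\
u&=0&&\text{on }(0,T)\times\partial D,\\
u(0,\cdot)&=u_0&&\text{in }D.
\end{aligned}
\end{equation}
The dependence of $A$ on $(t,x)$ will usually be suppressed. We say that $A\in\mathcal A_p$ if $A$ is measurable in $(t,x)$ and there are $0<\nu\le\Lambda$ such that, for all $\xi\ne\zeta$ in $\R^d$ and $\lambda>0$,
\begin{align}
A(\lambda\xi)&=\lambda^{p-1}A(\xi),\tag{A1}\\
(A(\xi)-A(\zeta))\cdot(\xi-\zeta)&\geq\nu(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\tag{A2}\\
|A(\xi)-A(\zeta)|&\leq\Lambda(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|.\tag{A3}
\end{align}
We say that $A\in\mathcal P_p$ if, in addition, $A$ is the gradient in $\xi$ of a potential. The main example is
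\begin{equation}\label{model}
A(t,x,\xi)=(a(t,x)\xi\cdot\xi)^{\frac{p-2}2}a(t,x)\xi,\qquad a\text{ bounded, symmetric, uniformly elliptic.}
\end{equation}
Theorems~\ref{t:uni} and~\ref{t:non} give the following answer. The positive statements hold for all $d\geq1$ and the negative ones for all $d\geq2$.
\begin{itemize}
\item Weak solutions of \eqref{P} are unique for all $D$, $T$, $u_0$ and $A\in\mathcal A_p$ if and only if $(q-1)(q-p+1)\leq0$.
\item For $A\in\mathcal P_p$ they are unique if $q>1-1/p$. If $q<1-1/p$, uniqueness fails for an operator of the form \eqref{model}.
\end{itemize}
We do not decide the single exponent $q=1-1/p$ in the class $\mathcal P_p$, which for $p=2$ is $m=2$. We also do not treat the time-dependent boundary values considered in \cite{ALP,AP}.

Section~\ref{s:weak} introduces weak solutions and bounds their energy on level sets. Section~\ref{s:prod} contains the product rule, and Section~\ref{s:uni} the $L^1$-contraction principle. The counterexample needs a stability estimate (Section~\ref{s:stab}) and a periodic operator whose mean flux decreases along a ray (Section~\ref{s:cell}). It is completed in Section~\ref{s:non}. Three standard arguments are deferred to the Appendix.

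\section{Weak solutions}\label{s:weak}
\begin{definition}\label{d:weak}
A function $u\in L^\infty(Q_T)\cap L^p(0,T;W^{1,p}_0(D))$ is a weak solution of \eqref{P} if, with $F=A(\nabla u)$,
\begin{equation}\label{weak}
\iint_{Q_T}(b(u)-b(u_0))\,\partial_t\varphi=\iint_{Q_T}F\cdot\nabla\varphi\qquad\text{for all }\varphi\in C_c^\infty([0,T)\times D).
\end{equation}
\end{definition}
Since $u_0$ is bounded, the boundedness of $u$ is what the weak maximum principle gives for the usual energy solutions. We need the following form of \cite[Lemma 1.5]{AL}, in which $b$ may be any continuous increasing function.

\begin{lemma}\label{l:chain}
Let $u\in L^\infty(Q_T)\cap L^p(0,T;W_0^{1,p}(D))$ and $F\in L^{p'}(Q_T)^d$ satisfy \eqref{weak}. Let $\phi\in C^1(\R)$ be nondecreasing with $\phi(0)=0$, and put $B(r)=\int_0^r\phi\,db$. Then, for a.e.\ $t$,
\[\int_DB(u(t))-\int_DB(u_0)+\iint_{Q_t}\phi'(u)F\cdot\nabla u=0.\]
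\end{lemma}
\begin{proof}
See Subsection~\ref{a:chain}.
\end{proof}

\begin{lemma}\label{l:level}
Let $u$ be a weak solution, $\rho=b(u)$ and $K=\|b(u_0)\|_{L^1(D)}$. For every Borel function $\psi\geq0$,
\begin{equation}\label{level}
\iint_{Q_T}\psi(u)A(\nabla u)\cdot\nabla u\leq K\int_\R\psi .
\end{equation}
If $q>1-1/p$, then $\rho\in L^p(0,T;W_0^{1,p}(D))$, $\nabla\rho=b'(u)\nabla u$, and for $\gamma>0$
\begin{equation}\label{strip}
\|\nabla\rho\|_{L^p(\{|\rho|\le\gamma\})}\leq C\gamma^{1-\frac1{qp'}},\qquad
\|A(\nabla u)\|_{L^{p'}(\{|\rho|\le\gamma\})}\leq C\gamma^{\frac1{qp'}}.
\end{equation}
\end{lemma}
\begin{proof}
For $0\le\psi\in C_c(\R)$ take $\phi(r)=\int_0^r\psi$ in Lemma~\ref{l:chain}. Then $0\leq B\leq\|\psi\|_1|b|$, and \eqref{level} follows. This is an inequality between measures, so it extends to Borel functions. The choices $\psi=|b'|^p\chi_{\{|b|\le\gamma\}}$ and $\psi=\chi_{\{|b|\le\gamma\}}$ give \eqref{strip}, because $|b'|^p$ is locally integrable when $q>1-1/p$. In particular $b'(u)\nabla u\in L^p$. The claims about $\rho$ follow by approximating $b$ with $\int_0^r\min(b',n)$.
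\end{proof}

\section{Product rule and renormalization}\label{s:prod}
The next statement is a deterministic version, for a general function of two variables, of the product rule in \cite{SZ}.

\begin{proposition}\label{p:prod}
Let $c\in\R$, and let $\rho,\sigma$ be bounded with $\rho-c,\ \sigma-c\in L^p(0,T;W_0^{1,p}(D))$. Assume $\partial_t\rho=\Div F$ and $\partial_t\sigma=\Div\tilde F$ with $F,\tilde F\in L^{p'}(Q_T)^d$. Let $E$ have a Lipschitz gradient on a closed rectangle containing $(c,c)$ and the range of $(\rho,\sigma)$, and let $\nabla E(c,c)=0$. Then $\rho,\sigma\in C([0,T];L^2(D))$ and, for all $t$,
\[\Big[\int_DE(\rho,\sigma)\Big]_0^t=-\iint_{Q_t}\DD[E],\qquad
\DD[E]:=F\cdot\nabla\big(E_\rho(\rho,\sigma)\big)+\tilde F\cdot\nabla\big(E_\sigma(\rho,\sigma)\big).\]
\end{proposition}
\begin{proof}
See Subsection~\ref{a:prod}.
\end{proof}

In the rest of this section and in the next one, $u,v$ are weak solutions, $\rho=b(u)$, $\sigma=b(v)$, $F=A(\nabla u)$ and $\tilde F=A(\nabla v)$. The time $t$ is fixed. The following lemma defines the flux of $u$ through a level, weighted by a function of $v$.

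\begin{lemma}\label{l:flux}
Let $q>1-1/p$, and let $H\in C^\infty(\R;[0,1])$ vanish near $0$. There is a continuous function $\ell=\ell[u;H(\sigma)]:\R\to[0,K]$ such that, for all Borel $\psi\geq0$,
\[\iint_{Q_t}H(\sigma)\psi(\rho)\,F\cdot\nabla\rho=\int_\R\psi(c)\,\ell(c)\,dc.\]
\end{lemma}
\begin{proof}
Let $\psi\in C_c^\infty(\R)$. Proposition~\ref{p:prod} with $E=H(\sigma)\int\psi(c)(\rho-c)_+\,dc$ gives the identity with
\begin{align*}
\ell(c)={}&-\Big[\int_DH(\sigma)(\rho-c)_+\Big]_0^t-\iint_{Q_t}(\rho-c)_+\tilde F\cdot\nabla H'(\sigma)\\
&-\iint_{Q_t}\chi_{\{\rho>c\}}\big(F\cdot\nabla H(\sigma)+H'(\sigma)\tilde F\cdot\nabla\rho\big).
\end{align*}
Both $F$ and $\nabla\rho$ vanish a.e.\ on $\{\rho=c\}$, so $\ell$ is continuous. The identity extends to Borel $\psi$, and \eqref{level} gives $0\le\ell\leq K$.
\end{proof}

\section{Uniqueness of weak solutions}\label{s:uni}
\begin{theorem}\label{t:uni}
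Assume that $A\in\mathcal A_p$ and $(q-1)(q-p+1)\leq0$, or that $A\in\mathcal P_p$ and $q>1-1/p$. If $u,v$ are weak solutions of \eqref{P} with initial data $u_0,v_0$, then for all $t\in[0,T]$
\[\int_D\big(b(u(t))-b(v(t))\big)_+\leq\int_D\big(b(u_0)-b(v_0)\big)_+.\]
In particular, \eqref{P} has at most one weak solution.
\end{theorem}

In all these cases $q>1-1/p$, so the results of Section~\ref{s:prod} apply. If $q=1$, it suffices to take for $E$ smooth convex approximations of $(\rho-\sigma)_+$ that depend only on $\rho-\sigma$ and vanish for $\rho\le\sigma$. From now on let $q\neq1$. The hypotheses of the theorem enter through one inequality.

\begin{lemma}\label{l:alg}
There are $\vartheta\in(0,1)$, $C>0$ and piecewise continuous functions $c_0,c_1$ on $(0,1)$ with
\begin{equation}\label{cc}
r\le c_0,\quad r\leq c_1\leq Cr^\vartheta,\quad 1-c_1\geq\vartheta(1-r),\quad 1+r-c_0-c_1\geq\vartheta(1-r)(1-c_1),
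\end{equation}
such that, for $0<\lambda<1$, $r=\lambda^q$ and all $\xi,\zeta\in\R^d$,
\begin{equation}\label{star}
\lambda^{q-1}A(\xi)\cdot\zeta+A(\zeta)\cdot\xi\leq c_0(r)A(\xi)\cdot\xi+c_1(r)\lambda^{-1}A(\zeta)\cdot\zeta .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Case 1: $A\in\mathcal P_p$.} The potential $\frac1pA(\xi)\cdot\xi$ is convex. Together with (A1) this gives
\[A(\xi)\cdot\zeta\leq\frac\mu{p'}A(\xi)\cdot\xi+\frac{\mu^{1-p}}pA(\zeta)\cdot\zeta\qquad(\mu>0).\]
We use this with $\mu=\lambda^{1/p}$, and again with $\xi,\zeta$ exchanged and $\mu=\lambda^{-1/p}$. With $\beta=1/(qp')\in(0,1)$ we obtain \eqref{star} for
\[c_0=\frac{r^{1-\beta}}{p'}+\frac{r^\beta}p,\qquad c_1=\frac{r^{1-\beta}}{p}+\frac{r^\beta}{p'}.\]

\emph{Case 2: $q$ lies strictly between $1$ and $p-1$.} Then $k=\frac{q-1}{p-2}$ and $\beta=\frac{1-k}q$ belong to $(0,1)$, since $q=k(p-1)+1-k$. Apply (A2) to $\lambda^k\xi$ and $\zeta$, and divide by $\lambda^k$. The result is \eqref{star} with $c_0=r^{1-\beta}$ and $c_1=r^\beta$.

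In both cases $1+r-c_0-c_1=(1-r^\beta)(1-r^{1-\beta})$. Since $1-r^s\geq s(1-r)$ for $0<s<1$, \eqref{cc} holds with $\vartheta=\beta(1-\beta)$.

\emph{Case 3: $q=p-1$.} Young's inequality with the weights of Case 1 gives \eqref{star} with $c_0=c_1=\frac\Lambda\nu(r^{1/p}+r^{1/p'})$. We use this choice on an interval $(0,r_0]$ on which $c_0\leq1/4$.

For $r>r_0$ write $\zeta=\lambda\eta$, $n=|\xi|+|\eta|$ and $G=(A(\eta)-A(\xi))\cdot(\eta-\xi)$. The left side of \eqref{star} equals $r(A(\xi)\cdot\xi+A(\eta)\cdot\eta-G)$. By (A2) and (A3),
\[\varepsilon\big(A(\eta)\cdot\eta-A(\xi)\cdot\xi\big)\leq C\varepsilon n^{p-1}|\eta-\xi|\leq\tfrac12G+C\varepsilon^2n^p,\qquad n^p\leq C(A(\xi)\cdot\xi+G).\]
For small $\varepsilon>0$ the first expression is therefore at most $G+C_1\varepsilon^2A(\xi)\cdot\xi$. This gives \eqref{star} with $c_1=1-\varepsilon$ and $c_0=r(1+\varepsilon+C_1\varepsilon^2)$. Take $\varepsilon=\varepsilon_1(1-r)$ with $\varepsilon_1$ small and $C_1\varepsilon_1\leq1/2$. Then $1+r-c_0-c_1\geq\frac12(1-r)(1-c_1)$, and \eqref{cc} holds on $(0,1)$ for small $\vartheta$.
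\end{proof}

We now construct renormalizations that approximate $(\rho-\sigma)_+$ in the positive quadrant and are homogeneous of degree slightly larger than one.

\begin{lemma}\label{l:ent}
For small $\kappa>0$ and $0<\theta<1/2$ there is a nonincreasing Lipschitz function $g:[0,\infty)\to[0,1]$, constant near $0$ and zero on $[1,\infty)$, with the following properties. Put $e(r)=\int_r^\infty g$ and $E(\rho,\sigma)=\rho^{1+\kappa}e(\sigma/\rho)$. Then a.e.\ on $\{u>0,v>0\}$
\begin{equation}\label{ent}
\DD[E]\geq-\omega_\kappa(\theta)\Big(\rho^\kappa\frac{F\cdot\nabla u}u+\sigma^\kappa\frac{\tilde F\cdot\nabla v}v\Big),\qquad\lim_{\theta\to0}\omega_\kappa(\theta)=0.
\end{equation}
Moreover, $\lim_{\kappa\to0}\lim_{\theta\to0}g=1$ pointwise on $[0,1)$.
\end{lemma}
\begin{proof}
Let $\lambda=v/u$, $r=\sigma/\rho=\lambda^q$ and $w=-rg'(r)\ge0$. Only $r<1$ matters. We have
\[\rho E_{\rho\rho}=\rho^\kappa\big(\kappa(1+\kappa)e+2\kappa rg+rw\big),\qquad \sigma E_{\sigma\sigma}=\rho^\kappa w,\qquad\rho E_{\rho\sigma}=-\rho^\kappa(\kappa g+w).\]
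Since $\nabla\rho=q\rho\nabla u/u$ and $\nabla\sigma=q\sigma\nabla v/v$, the mixed terms of $\DD[E]$ add up to
\[q\,\frac{\rho E_{\rho\sigma}}{u}\big(\lambda^{q-1}F\cdot\nabla v+\tilde F\cdot\nabla u\big).\]
Hence \eqref{star} gives
\[\DD[E]\geq q\rho^\kappa\Big(\Gamma_0\frac{F\cdot\nabla u}u+\Gamma_1\frac{\tilde F\cdot\nabla v}v\Big),\]
where
\[\Gamma_0=\kappa(1+\kappa)e+2\kappa rg+rw-c_0(\kappa g+w),\qquad\Gamma_1=w-c_1(\kappa g+w).\]

Consider first the function
\[\bar g(r)=\exp\Big(-\kappa\int_0^r\frac{c_1(s)}{s(1-c_1(s))}\,ds\Big),\qquad0\le r<1,\]
and mark the associated quantities by a bar. By \eqref{cc}, $\bar g$ decreases strictly from $1$ to $0$, and $(1-s)|\bar g'(s)|\leq C\kappa s^{\vartheta-1}\bar g(s)$. Therefore
\[\bar e(r)=(1-r)\bar g(r)-\int_r^1(1-s)|\bar g'(s)|\,ds\geq(1-C\kappa)(1-r)\bar g(r).\]
Since $\bar w=\kappa\bar gc_1/(1-c_1)$, we have $\bar\Gamma_1=0$ and
\[\frac{\bar\Gamma_0}\kappa=(1+\kappa)\bar e+\bar g\Big(\frac{1+r-c_0-c_1}{1-c_1}-(1-r)\Big)\geq(\vartheta-C\kappa)(1-r)\bar g .\]
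This is nonnegative for small $\kappa$. We also require $\kappa\leq\vartheta/2$.

Now put $g=\min(\max(\bar g,\theta),1-\theta)-\theta$ on $[0,1)$, and define $r_-<r_+$ by $\bar g(r_-)=1-\theta$ and $\bar g(r_+)=\theta$. Then $0\leq\bar g-g\leq2\theta$. For $r>r_+$ both $\Gamma_i$ vanish. On $(r_-,r_+)$ we have $w=\bar w$, so $\Gamma_0\geq-C\theta$ and $\Gamma_1\geq0$. On $(0,r_-)$ we have $w=0$. There $\Gamma_0\geq\bar\Gamma_0+(c_0-r)\bar w-C\theta\geq-C\theta$ and
\[\rho^\kappa\Gamma_1\geq-C\rho^\kappa r^\vartheta\geq-Cr_-^{\vartheta/2}\sigma^\kappa .\]
The finitely many exceptional values of $r$ cause no difficulty, because $\nabla r=0$ a.e.\ on level sets of $r$. As $r_-\to0$ for $\theta\to0$, we obtain \eqref{ent}. The last claim follows from the formula for $\bar g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uni}]
Let $\mathcal H$ be the set of smooth functions $H:\R\to[0,1]$ that vanish on $(-\infty,c]$ for some $c>0$. The two numbers
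\[L_v=\sup_{H\in\mathcal H}\ell[v;H(\rho)](0),\qquad L_u=\sup_{H\in\mathcal H}\ell[u;H(-\sigma)](0)\]
are finite by Lemma~\ref{l:flux}. They are the flux of $v$ through the level zero where $u>0$, and the flux of $u$ through the level zero where $v<0$. We claim that
\begin{equation}\label{claim}
\Big[\int_D(\rho_+-\sigma_+)_+\Big]_0^t\leq L_v-L_u.
\end{equation}
The pair $(-v,-u)$ solves the equation with the operator $-A(-\xi)$, which satisfies the same assumptions. Passing to this pair exchanges $L_u$ and $L_v$. So \eqref{claim} also gives $[\int_D(\sigma_--\rho_-)_+]_0^t\leq L_u-L_v$. Adding the two inequalities proves the theorem, since
\[(\rho-\sigma)_+=(\rho_+-\sigma_+)_++(\sigma_--\rho_-)_+ .\]

To prove \eqref{claim}, let $M\geq1$ bound $|\rho|$ and $|\sigma|$. Fix $h\in\mathcal H$ with $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. Take $E$ from Lemma~\ref{l:ent}, extended by zero for $\rho\le0$, and put $E^\gamma=h(\rho/\gamma)E$ for $\gamma>0$. There is $\sigma_0>0$ such that, for $0\leq\sigma\leq\sigma_0$,
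\[E^\gamma=\alpha_0(\rho)-\alpha_1(\rho)\sigma,\qquad\alpha_0=e(0)\rho^{1+\kappa}h(\rho/\gamma),\quad\alpha_1=g(0)\rho^\kappa h(\rho/\gamma).\]
For $\tau<\sigma_0$ let $P$ be the convolution of the positive part with an even mollifier supported in $[-\tau,\tau]$. We apply Proposition~\ref{p:prod} to $E^\gamma(\rho,P(\sigma))$ and let $\tau$, $\gamma$, $\theta$, $\kappa$ tend to zero in this order.

\emph{The limit $\tau\to0$.} On $\{\sigma\geq\tau\}$ the integrand is $\DD[E^\gamma]$. On $\{\sigma<\tau\}$ it is
\[\alpha_0''F\cdot\nabla\rho-\alpha_1P''\tilde F\cdot\nabla\sigma-\alpha_1''PF\cdot\nabla\rho-\alpha_1'P'(F\cdot\nabla\sigma+\tilde F\cdot\nabla\rho).\]
The integrals of the last two terms tend to zero. Indeed, $P\leq\tau$ on this set, $P'=0$ for $\sigma\leq-\tau$, and $\nabla\sigma=\tilde F=0$ a.e.\ on $\{\sigma=0\}$. By Lemma~\ref{l:flux},
\[\iint_{Q_t}\alpha_1P''\tilde F\cdot\nabla\sigma\leq M^\kappa\int_\R P''(c)\,\ell[v;h(\rho/\gamma)](c)\,dc,\]
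and the limit of the right side is at most $M^\kappa L_v$. Thus
\begin{equation}\label{tanaka}
\Big[\int_DE^\gamma(\rho,\sigma_+)\Big]_0^t\leq M^\kappa L_v-\iint_{Q_t\cap\{\sigma>0\}}\DD[E^\gamma]-\iint_{Q_t\cap\{\sigma\leq0\}}\alpha_0''F\cdot\nabla\rho .
\end{equation}

\emph{The limit $\gamma\to0$.} On $\{\sigma>0\}$, the difference $\DD[E^\gamma]-h(\rho/\gamma)\DD[E]$ is supported in $\{\gamma\leq\rho\leq2\gamma,\ \sigma\leq\rho\}$ and bounded by
\[C\gamma^{\kappa-1}(|\nabla\rho|+|\nabla\sigma|)(|F|+|\tilde F|).\]
By \eqref{strip} and H\"older's inequality its integral is $O(\gamma^\kappa)$. The same holds for the terms of $\alpha_0''F\cdot\nabla\rho$ in which $h$ is differentiated. The bracket in \eqref{ent} is integrable by \eqref{level}. In the remaining part of the last integral of \eqref{tanaka} we use $\chi_{\{\sigma\le0\}}\geq H(-\sigma)$, where $H\in\mathcal H$ is arbitrary. We arrive at
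\[\Big[\int_DE(\rho,\sigma_+)\Big]_0^t\leq M^\kappa L_v+C_\kappa\omega_\kappa(\theta)-e(0)(1+\kappa)\int_0^M\kappa c^{\kappa-1}\,\ell[u;H(-\sigma)](c)\,dc .\]

\emph{The limits $\theta\to0$ and $\kappa\to0$.} Here $E(\rho,\sigma_+)\to(\rho_+-\sigma_+)_+$ boundedly and $e(0)\to1$. The measures $\kappa c^{\kappa-1}dc$ on $[0,M]$ converge to the unit mass at $0$. Since $\ell$ is continuous, taking the supremum over $H$ gives \eqref{claim}.
\end{proof}

\section{Stability of positive solutions}\label{s:stab}
We turn to the counterexample. Let $\T=\R/2\pi\mathbb Z$, let $O=I\times\T$ with a bounded open interval $I$, and let $A\in\mathcal A_p$ on $(0,T)\times O$. The results of Sections~\ref{s:weak} and~\ref{s:prod} hold on $O$ with the same proofs.

Let $0<\gamma\leq v_0\leq M$, with $\gamma$ and $M$ constant. A \emph{positive solution with data $(v_0,\gamma)$} is a function $v$ with $\gamma\leq v\leq M$ and $v-\gamma\in L^p(0,T;W_0^{1,p}(O))$ that satisfies \eqref{weak} with $F=A(\nabla v)$ and initial datum $v_0$.

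Such a function exists. To see this, modify $b$ outside $[\gamma,M]$ so that it is smooth with $b'$ bounded above and away from zero. The unknown $z=b(v)-b(\gamma)$ then solves $\partial_tz=\Div a(t,x,z,\nabla z)$ with zero boundary values. The Carath\'eodory field $a$ is $p$-coercive, has growth of order $p-1$ and is strictly monotone in $\nabla z$. For such fields and initial data in $L^2$, a solution in $L^p(0,T;W_0^{1,p}(O))\cap C([0,T];L^2(O))$ exists by the theory of parabolic Leray--Lions equations \cite{Lions}. Testing with $z_-$ and $(z-b(M)+b(\gamma))_+$ gives $\gamma\le v\le M$.

\begin{lemma}\label{l:stab}
Let $v\le M$ be a positive solution with boundary value $\gamma$. Let $U$ take values in a compact subset of $(0,M]$, with $U-\gamma\in L^p(0,T;W^{1,p}_0(O))$ and
\[\partial_tb(U)=\Div(A(\nabla U)+R),\qquad|R|\leq\epsilon|\nabla U|^{p-1},\]
for a measurable function $0\le\epsilon\leq M$. Then, for $0<\delta\leq\delta_0$ and all $t$,
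\[\Big[\int_O|b(U)-b(v)|\Big]_0^t\leq C\delta+C\int_0^t\!\!\int_O\Big(\delta b(U)+\frac{\epsilon^2}{\delta b(U)}\Big)\frac{|\nabla U|^p}U .\]
The constants $\delta_0,C$ depend only on $p,q,\nu,\Lambda,M$ and an upper bound for $|O|$. In particular, the $L^1$-distance between $b(U)$ and $b(v)$ does not exceed its initial value if $R=0$.
\end{lemma}
\begin{proof}
We first note that
\begin{equation}\label{pert}
(A(\xi)-A(\zeta)+\Xi)\cdot(\xi-\zeta)\geq-Cs^2|\xi|^p\qquad\text{if }|\Xi|\leq s|\xi|^{p-1},\ s\leq s_0,
\end{equation}
where $C$ depends on $s_0$. If $|\zeta|\geq N|\xi|$ with $N=N(s_0)$ large, the left side is nonnegative by (A2). Otherwise \eqref{pert} follows from (A2) and Young's inequality.

Let $Z$ be smooth, even and convex, with $Z(0)=0$, $Z'=1$ on $[1,\infty)$ and $Z''\leq2$. Put $\rho=b(U)$, $\sigma=b(v)$, $F=A(\nabla U)+R$ and
\[\omega=\delta\rho^2,\qquad\tau=\frac{\rho-\sigma}\omega,\qquad E=\omega Z(\tau),\qquad a=1-2\delta\rho\tau .\]
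Then $|\rho-\sigma|-\omega\leq E\leq|\rho-\sigma|$. Also $E_\sigma=-Z'$ and $E_\rho=Z'+2\delta\rho(Z-\tau Z')$, so
\[\DD[E]=Z''(\tau)\nabla\tau\cdot(aF-A(\nabla v))+2\delta(Z-\tau Z')F\cdot\nabla\rho .\]
As $|Z-\tau Z'|\le1$, the last term is at least $-C\delta\rho|\nabla U|^p/U$.

The first term is supported in $\{|\tau|\leq1\}$. There $\sigma/\rho$, $a$ and $\mu:=ab'(U)/b'(v)$ are all equal to $1+O(\delta\rho)$. Consequently
\[\nabla\tau=\frac{b'(v)}\omega(\mu\nabla U-\nabla v),\qquad|aF-A(\mu\nabla U)|\leq C(\delta\rho+\epsilon)|\nabla U|^{p-1},\qquad\frac{b'(v)}\omega\leq\frac C{\delta\rho U}.\]
By \eqref{pert} the first term is at least $-C(\delta\rho+\epsilon)^2|\nabla U|^p/(\delta\rho U)$. Proposition~\ref{p:prod} with $c=b(\gamma)$ gives the estimate. For the last assertion take $\epsilon=0$ and let $\delta\to0$.
\end{proof}

\section{A periodic operator with decreasing flux}\label{s:cell}
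Let $d\geq2$, and denote the mean over $\theta\in\T$ by $\langle\cdot\rangle$. Subscripts of $\mathsf A$ denote components.

\begin{proposition}\label{p:cell}
Let $(q-1)(q-p+1)>0$. There are a field $\mathsf A(\theta,\xi)$ satisfying (A1)--(A3) uniformly in $\theta\in\T$, numbers $c>0$ and $1=s_0<s_1$, and functions $\chi_0,\chi_1\in C^\infty(\T)$ such that
\begin{equation}\label{cell}
\mathsf A_2(\theta,s_ie_1+\chi_i'e_2)=-cs_i^{q-1}\chi_i\qquad(i=0,1),
\end{equation}
and such that the means $J_i=\langle j_i\rangle$ of $j_i=\mathsf A_1(\theta,s_ie_1+\chi_i'e_2)$ satisfy
\[0<J_1<J_0.\]
The field $\mathsf A$ is smooth for $\xi\neq0$ and odd in $\xi$. It is linear in $\xi$ if $p=2$. If $q<1-1/p$, it can be taken of the form \eqref{model}.
\end{proposition}
\begin{proof}
For $\tau^2<4(p-1)$ put
\[G_\tau(\xi)=e^{\tau\xi_1\xi_2/|\xi|^2}|\xi|^{p-2}\xi\quad(p\neq2),\qquad G_\tau(\xi)=\xi+\tau\xi_2e_1\quad(p=2).\]
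The gradient of $\xi_1\xi_2$ along the unit sphere has length at most $1$. So if $p\ne2$, $|\xi|=1$ and $\eta=\eta_r\xi+\eta^\perp$ with $\eta^\perp\cdot\xi=0$, then
\[DG_\tau(\xi)\eta\cdot\eta\geq e^{\tau\xi_1\xi_2}\big((p-1)\eta_r^2-|\tau||\eta_r||\eta^\perp|+|\eta^\perp|^2\big).\]
This form is positive definite, and for $p=2$ positivity is clear. By homogeneity and integration along segments, $G_\tau$ satisfies (A1)--(A3), locally uniformly in $\tau$. Furthermore $G_\tau(e_1)=e_1$, and $DG_\tau(e_1)$ maps $e_1$ to $(p-1)e_1$ and $e_2$ to $\tau e_1+e_2$.

Let $z\in\R$ and $c>0$ be parameters. Define functions of $\theta$ by
\begin{gather*}
f=\cos\theta,\qquad\chi_0=-\frac fc,\qquad P=\frac{(p-1+z)^2}{4(p-1)}f^2+c,\\
W=\Big(\frac{(p-1-z)^2}{4(p-1)}f^2+c\Big)^{1/2},\qquad\tau=\frac{(z-p+1)f}W .
\end{gather*}
Then $W^2=P-zf^2$ and $\max\tau^2<4(p-1)$. Let
\[\xi^*=(1,\chi_0'),\qquad F^*=(P-f\chi_0',\,f),\qquad N=\frac1P\begin{pmatrix}P-f\chi_0'&f\\-W\chi_0'&W\end{pmatrix},\]
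where vectors are extended by zeros and $N$ by the identity if $d>2$. We have $\det N=W/P>0$ and $N\xi^*=e_1$. We set
\[\mathsf A(\theta,\xi)=P\,N^{\top}G_{\tau}(N\xi).\]
This field satisfies (A1)--(A3), and $\mathsf A(\theta,\xi^*)=F^*$. In particular \eqref{cell} holds for $i=0$.

Let $a=D_\xi\mathsf A(\theta,\xi^*)$. From $Ne_2=(f,W)/P$ we get $DG_\tau(e_1)Ne_2=(zf,W)/P$. Hence $ae_2\cdot\xi^*=zf$ and $ae_2\cdot e_2=1$, so that
\[a\xi^*=(p-1)F^*,\qquad ae_2=(zf-\chi_0',\,1).\]
The map $\phi\mapsto\phi'+c\phi$ is invertible from $C^1(\T)$ to $C(\T)$. By the implicit function theorem, the equation
\[\mathsf A_2(\theta,se_1+\chi'e_2)+cs^{q-1}\chi=0\]
therefore has a $C^1$ branch of solutions $\chi^s$ for $s$ near $1$, with $\chi^1=\chi_0$. As $\partial_{\xi_2}\mathsf A_2>0$, each $\chi^s$ is smooth.

Write $\partial_s\chi^s|_{s=1}=\chi_0+\phi$ and $Q=q-p+1$. The derivative of $se_1+(\chi^s)'e_2$ at $s=1$ is $\xi^*+\phi'e_2$. Differentiating the equation gives $\phi'+c\phi=Qf$, whence
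\[\phi'=\frac{Q(\cos\theta-c\sin\theta)}{1+c^2}.\]
The mean flux $J(s)=\langle\mathsf A_1(\theta,se_1+(\chi^s)'e_2)\rangle$ satisfies $J(1)=\langle P\rangle>0$ and
\[J'(1)=(p-1)\langle P\rangle+\langle(zf-\chi_0')\phi'\rangle=\frac{(p-1+z)^2}8+(p-1)c+\frac{(1+z)Q}{2(1+c^2)} .\]
For $z=1-p-2Q$ this tends to $-\frac12(q-1)(q-p+1)<0$ as $c\to0$. For $z=p-1$ it tends to $\frac12(pq-p+1)$, which is negative if $q<1-1/p$. In the second case $\tau=0$, and $\mathsf A$ has the form \eqref{model} with the matrix $P^{2/p}N^\top N$. In either case we fix a small $c$, then $s_1>1$ close to $1$, and put $\chi_1=\chi^{s_1}$.
\end{proof}

\section{Non-uniqueness of weak solutions}\label{s:non}
\begin{theorem}\label{t:non}
Let $d\geq2$ and $(q-1)(q-p+1)>0$. There are a smooth bounded domain $D\subset\R^d$, a time $T>0$, an operator $A\in\mathcal A_p$ and a Lipschitz function $u_0\geq0$ vanishing on $\partial D$ for which \eqref{P} has two different nonnegative weak solutions. If $p=2$, then $A$ is linear in $\xi$. If $q<1-1/p$, then $A$ can be taken of the form \eqref{model}.
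\end{theorem}

We place finer and finer copies of $\mathsf A$ near the boundary. This produces two approximate solutions, of which the larger one loses less mass. Lemma~\ref{l:stab} then shows that this is incompatible with uniqueness.

\begin{proof}
We work first on $\Sigma=(0,2L)\times\T$ with coordinates $(x,y)$. Here $L>1$ is fixed so close to $1$ that $(L-1)J_0^{1/(p-1)}<(s_1-1)/2$. All objects are defined for $x\leq L$ and extended by reflection in $\{x=L\}$. The time $T$ will be small, and the constants $C$ do not depend on it.

\emph{Step 1: the boundary layer $0<x\leq1$.} Choose $1=x_0>x_1>\dots\to0$ with $x_{n+1}\geq x_n/2$, and let $I_n=(x_{n+1},x_n]$. Choose cutoffs $0\leq\zeta_n\leq1$ in $C_c^\infty(x_{n+1},x_n)$ and numbers $\varepsilon_n$ with $1/\varepsilon_n\in\mathbb N$. Let $\Psi_i$ be a periodic primitive of $j_i-J_i$. For $x\in I_n$ we define
\begin{gather*}
c_n=\frac{c}{qx_n^{q-1}},\qquad\theta=\frac y{\varepsilon_n}-\frac{c_nt}{\varepsilon_n^2},\qquad A(t,x,y,\xi)=\mathsf A(\theta,\xi),\qquad U_i=s_ix+\varepsilon_n\zeta_n(x)\chi_i(\theta),\\
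F_i=\Big(J_i+\zeta_n\Psi_i'(\theta),\ -\frac{c_n}{\varepsilon_n}\big(b(U_i)-b(s_ix)\big)-\varepsilon_n\zeta_n'\Psi_i(\theta)\Big).
\end{gather*}
Since $\partial_tU_i=-(c_n/\varepsilon_n)\partial_yU_i$, we have
\begin{equation}\label{exact}
\partial_tb(U_i)=\Div F_i .
\end{equation}
Near each $x_n$ we have $U_i=s_ix$ and $F_i=J_ie_1$, so \eqref{exact} holds across these points.

As $\varepsilon_n\to0$, uniformly in $(t,x,y)$ with $x\in I_n$,
\[\nabla U_i-(s_i,\zeta_n\chi_i')\to0,\qquad F_i-\Big(J_i+\zeta_n(j_i-J_i),\ -c\Big(\frac{s_ix}{x_n}\Big)^{q-1}\zeta_n\chi_i\Big)\to0 .\]
Let $R_i=F_i-A(\nabla U_i)$. For small $\varepsilon_n$ we thus have
\begin{equation}\label{bounds}
x/2\le U_0<U_1\leq Cx,\qquad\partial_xU_i\geq1/2,\qquad|\nabla U_i|+|R_i|\leq C .
\end{equation}
On $\{\zeta_n=1\}$, \eqref{cell} gives $|R_i|\leq C(x_n-x_{n+1})/x_n+o(1)$ as $\varepsilon_n\to0$.

We now choose the parameters. First we divide each dyadic interval into sufficiently many equal parts $I_n$. Next we take $\zeta_n=1$ outside a set of sufficiently small measure. Last we take each $\varepsilon_n$ sufficiently small. In this way we achieve \eqref{bounds} and
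\begin{equation}\label{small}
\int_0^1\sup_{t,y}|R_i|^2\,x^{-q-1}\,dx\leq T^2 .
\end{equation}

\emph{Step 2: the interior $1\leq x\leq L$.} Here we put $A(\xi)=|\xi|^{p-2}\xi$. Fix a smooth function $\psi:[1,L]\to[0,1]$ that is positive on $[1,L)$, equal to $1$ near $1$ and equal to $L-x$ near $L$. Define
\[\varphi_i(x)=s_i+\int_1^x(J_i\psi)^{\frac1{p-1}},\qquad b(U_i)=b(\varphi_i)+tJ_i\psi',\qquad F_i=J_i\psi e_1 .\]
Then \eqref{exact} holds on all of $(0,T)\times\Sigma$. For small $T$ we have $1/2\le U_0<U_1\le C$ in the interior, by the choice of $L$. Since $\psi''$ vanishes near $L$, we have $\partial_xU_i=(1+O(t))\varphi_i'$. As $F_i=A(\nabla\varphi_i)$, the error $R_i=F_i-A(\nabla U_i)$ satisfies
\begin{equation}\label{inner}
|R_i|\leq CT|\nabla U_i|^{p-1}\qquad(1\leq x\leq L).
\end{equation}
In the boundary layer $U_i$ is a travelling wave in $y$, so the mass there is constant in time. Using $U_1>U_0$ and $\int_1^L\psi'=-1$, we obtain
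\begin{equation}\label{grow}
\int_\Sigma|b(U_1(t))-b(U_0(t))|=\Delta+4\pi(J_0-J_1)t,
\end{equation}
where $\Delta$ is the value of the left side at $t=0$.

\emph{Step 3: two solutions.} Put $u_0=U_0(0)$ and $\Sigma_n=(x_n,2L-x_n)\times\T$. On $\partial\Sigma_n$ we have $U_i=s_ix_n$, and $U_i(0)\geq s_ix_n$ in $\Sigma_n$. Let $w^n$, $v^n$, $\tilde v^n$ be positive solutions on $\Sigma_n$ with the respective data
\[\big(U_1(0),\,s_1x_n\big),\qquad\big(\max(u_0,s_1x_n),\,s_1x_n\big),\qquad\big(u_0,\,x_n\big).\]
We apply Lemma~\ref{l:stab} with $\delta=T^{3/2}$ to the pairs $(U_1,w^n)$ and $(U_0,\tilde v^n)$. By \eqref{bounds}, \eqref{small} and \eqref{inner}, and since $x^{q-1}$ is integrable at $0$, its right side is at most
\[C\delta+CT(\delta+T^2/\delta)\leq CT^{3/2},\]
uniformly in $n$. We apply the lemma also to $(w^n,v^n)$, with $R=0$. With all norms taken in $L^1(\Sigma_n)$ at time $t$, this yields
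\[\|b(U_1)-b(w^n)\|+\|b(U_0)-b(\tilde v^n)\|\leq CT^{3/2},\qquad\|b(w^n)-b(v^n)\|\leq\Delta .\]
The last bound uses $u_0\leq\max(u_0,s_1x_n)\leq U_1(0)$ in $\Sigma_n$. By \eqref{grow} and the triangle inequality,
\[\|b(v^n)-b(\tilde v^n)\|\geq4\pi(J_0-J_1)t-CT^{3/2}-o(1)\qquad(n\to\infty),\]
uniformly in $t$.

By Lemma~\ref{l:comp} below, subsequences of $v^n$ and $\tilde v^n$ converge to nonnegative weak solutions $v$ and $\tilde v$ of \eqref{P} on $\Sigma$. Both have the initial datum $u_0$. For small $T$,
\[\int_0^T\!\!\int_\Sigma|b(v)-b(\tilde v)|\geq2\pi(J_0-J_1)T^2-CT^{5/2}>0 .\]

\emph{Step 4: a Euclidean domain.} The operator $A$ is defined for $\xi\in\R^d$. Regarded as functions independent of the additional variables, $v$ and $\tilde v$ are solutions on $(0,2L)\times\T^{d-1}$. The map $(z',z_j,y)\mapsto(z',\sqrt{z_j}\cos y,\sqrt{z_j}\sin y)$ has constant Jacobian. We apply it $d-1$ times, each time after a translation that ensures $z_j\geq1$. This gives a diffeomorphism $\Phi$ with constant Jacobian from $[0,2L]\times\T^{d-1}$ onto the closure of a smooth bounded domain $D\subset\R^d$. For $d=2$ the domain is an annulus.

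The functions $v\circ\Phi^{-1}$ and $\tilde v\circ\Phi^{-1}$ solve \eqref{P} in $D$ for the operator $D\Phi\,A(D\Phi^\top\xi)$. This transformation preserves the class $\mathcal A_p$, linearity and the form \eqref{model}.
\end{proof}

\begin{remark}
The phenomenon also occurs without a boundary. Since $A$ is odd in $\xi$, we may reflect $A$ in $\{x=0\}$ and extend $v$ and $\tilde v$ as odd functions of $x$. This gives two sign-changing weak solutions with the same initial datum on the torus $(\R/4L\mathbb Z)\times\T^{d-1}$. Indeed, even test functions contribute zero by symmetry, and odd ones vanish on $\partial\Sigma$.
\end{remark}

\section{Appendix}
\subsection{Proof of Lemma~\ref{l:chain}}\label{a:chain}
Set $u=u_0$ and $F=0$ for negative times. Then $b(u(s))-b(u(s-h))=\Div\int_{s-h}^sF$ for a.e.\ $s$, and $b(u(s))\to b(u_0)$ weakly-$*$ in $L^\infty(D)$ as $s\to0$. By monotonicity,
\[\phi(r')(b(r)-b(r'))\leq B(r)-B(r')\leq\phi(r)(b(r)-b(r')).\]
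Insert $r=u(s)$ and $r'=u(s-h)$, integrate over $Q_t$, divide by $h$ and let $h\to0$. For a.e.\ $t$ the middle term tends to $\int_DB(u(t))-\int_DB(u_0)$. Both outer terms tend to $-\iint_{Q_t}F\cdot\nabla\phi(u)$. In the left one, the times $0<s<h$ do not contribute in the limit, by the weak-$*$ convergence. \qed

\subsection{Proof of Proposition~\ref{p:prod}}\label{a:prod}
Let $V=W_0^{1,p}(D)\cap L^2(D)$. The functions $\rho-c$ and $\sigma-c$ belong to $L^p(0,T;V)$ and have derivatives in $L^{p'}(0,T;V^*)$. Hence they are continuous with values in $L^2(D)$.

Let the subscript $h$ denote the average over $(s,s+h)$ in time. Then $\partial_t\rho_h=\Div F_h$ and $\partial_t\sigma_h=\Div\tilde F_h$. Since $\nabla E(c,c)=0$, the functions $E_\rho(\rho_h,\sigma_h)$ and $E_\sigma(\rho_h,\sigma_h)$ are bounded in $L^p(0,t;W_0^{1,p}(D))$ for $t<T$. Using them as test functions gives the identity for the averages. As $h\to0$ they converge weakly in that space, while $F_h\to F$ and $\tilde F_h\to\tilde F$ strongly in $L^{p'}$. This proves the identity for $t<T$, and for $t=T$ by continuity. \qed

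\subsection{Removing the boundary layer}
\begin{lemma}\label{l:comp}
Let $v^n\le M$ be positive solutions on $\Sigma_n$ with data $(v_0^n,\gamma_n)$. Extend $v^n$ and $v_0^n$ to $\Sigma$ by $\gamma_n$. If $\gamma_n\to0$ and $v_0^n\to u_0$ in $L^1(\Sigma)$, then a subsequence of $v^n$ converges a.e.\ to a weak solution of \eqref{P} on $\Sigma$.
\end{lemma}
\begin{proof}
Put $B_n(r)=\int_{\gamma_n}^r(s-\gamma_n)\,db(s)$. On $[0,M]$ these functions converge uniformly to $B(r)=\int_0^rs\,db(s)$. Lemma~\ref{l:chain}, applied to $v^n-\gamma_n$ and $b(\cdot+\gamma_n)$, gives
\begin{equation}\label{en}
\int_0^t\!\!\int_\Sigma A(\nabla v^n)\cdot\nabla v^n=\int_\Sigma B_n(v_0^n)-\int_\Sigma B_n(v^n(t))\qquad\text{for a.e.\ }t.
\end{equation}
So $v^n-\gamma_n$ is bounded in $L^p(0,T;W_0^{1,p}(\Sigma))$. Since $b$ is H\"older continuous on $[0,M]$, $b(v^n)$ is bounded in $L^p(0,T;W^{s,p}(\Sigma))$ for some $s>0$. For fixed $j$ and $n\geq j$, its time derivative is bounded in $L^{p'}(0,T;W^{-1,p'}(\Sigma_j))$.

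The Aubin--Lions lemma and a diagonal argument give a subsequence with $v^n\to v$ a.e. We may also assume $\nabla v^n\rightharpoonup\nabla v$ in $L^p$ and $A(\nabla v^n)\rightharpoonup F$ in $L^{p'}$. Then $v\in L^p(0,T;W_0^{1,p}(\Sigma))$, and $(v,F)$ satisfies \eqref{weak}. Comparing \eqref{en} with Lemma~\ref{l:chain} for $v$, we find
\[\int_0^t\!\!\int_\Sigma A(\nabla v^n)\cdot\nabla v^n\to\int_0^t\!\!\int_\Sigma F\cdot\nabla v\qquad\text{for a.e.\ }t.\]
Minty's monotonicity argument now yields $F=A(\nabla v)$.
\end{proof}

\end{document}
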